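\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cores}{cores}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bW}{\mathbf W}
\newcommand{\bV}{\mathbf V}
\newcommand{\bF}{\mathbf F}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\ur}{\mathrm{ur}}

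\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{Defi}[Th]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Washington's theorem over non-abelian fields]{Washington's theorem for non-abelian fields and for fine Selmer groups in anticyclotomic $\mathbb Z_q$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\ne q$ be primes and let $K_\infty$ be the anticyclotomic $\ZZ_q$-extension of an imaginary quadratic field $K$. Under a Heegner hypothesis, we prove two stabilization theorems.\newline
(1) The $2$-part of the class number is bounded in $FK_\infty/FK$ when $F$ is any number field of degree at most four, any dihedral field, or any sextic $A_5$-field.\newline
(2) The $p$-primary fine Selmer group of an elliptic curve over $\QQ$ stabilizes in $K_\infty/K$, whatever its mod $p$ representation and its reduction at $p$. The prime $p=2$ is allowed.\newline
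The proofs use no $L$-values. The non-vanishing they need comes from the unbounded denominators theorem.
\end{abstract}

\maketitle

\section{Introduction}
In a $\ZZ_q$-extension of a number field, the $q$-part of the class number obeys Iwasawa's formula. No comparable general theorem is known for the $p$-part when $p\neq q$. L.~C.~Washington \cite{Wa} proved that it is bounded in the cyclotomic $\ZZ_q$-extension of an abelian field, and W.~Sinnott \cite{Si} gave an algebraic proof. For certain abelian extensions of imaginary quadratic fields of class number one, J.~Lamplugh \cite{La} treated the tower ramified at one split prime, and D.~Kundu and A.~Lei \cite{KL} treated the anticyclotomic tower. These results all depend on explicit formulae for $L$-values of characters, which is why the fields are abelian.

Kundu and Lei also showed that bounded $p$-class numbers force the fine Selmer group of an abelian variety $A$ to stabilize, provided that $A[p]$ is rational over the base field. For a typical elliptic curve that base field is non-abelian, so the hypothesis cannot be verified by the results above. The purpose of this article is to pass from characters to two-dimensional representations in both problems.

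Throughout, $K$ is an imaginary quadratic field of discriminant $D$, and $p\ne q$ are primes such that \emph{$p$ splits in $K$ and $q\nmid D$}. We write $K_n$ for the $n$-th layer of the anticyclotomic $\ZZ_q$-extension $K_\infty/K$, and put
\[
\Sigma=\{q\}\cup\{\text{rational primes that split in }K\}.
\]

\begin{lthm}\label{thmA}
Let $p=2$. Let $F$ be a number field whose discriminant is divisible only by primes in $\Sigma$. Suppose that one of the following holds:
\begin{enumerate}[(i)]
\item $[F:\QQ]\le4$;
\item $F$ is contained in a ring class field of a real or imaginary quadratic field;
\item $F$ is a sextic field whose Galois closure has group $A_5$.
\end{enumerate}
Let $L$ be $FK$, or any field obtained from $FK$ by finitely many successive quadratic extensions unramified outside $\Sigma$. Then $\ord_2(h(LK_n))$ is constant for $n\gg0$.
\end{lthm}

Each such $F$ satisfies the splitting conditions for infinitely many $K$. For example, the cubic field of discriminant $-23$ does so for $K=\QQ(\sqrt{-7})$ and every odd $q\neq7$. Some condition on ramification is necessary. Indeed, inert primes other than $q$ split completely in $K_\infty$. If $L/K$ is quadratic and ramified at two of them, genus theory shows that the $2$-rank of $\Cl(LK_n)$ is at least $q^n-1$.

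Our second theorem concerns the $p$-primary fine Selmer group $\Sel_0$, whose definition is recalled in \S\ref{S:cons}. It needs no hypothesis on class numbers or on rational torsion. Put $k=\overline{\FF}_p$.

\begin{lthm}\label{thmB}
Let $A_{/\QQ}$ be an abelian variety with good reduction outside $\Sigma$. Suppose that each composition factor of the $G_\QQ$-module $A[p]\otimes k$ either has dimension one, or has dimension two and cyclotomic determinant. Then there is an integer $n_0$ such that restriction induces
\[
\Sel_0(A/K_{n_0})\simeq\Sel_0(A/K_n)\qquad\text{for all }n\ge n_0.
\]
\end{lthm}

The condition on composition factors holds for all elliptic curves, and more generally for all quotients of the Jacobians $J_0(M)$. When $p=2$, it also holds for the Jacobian of $y^2=f(x)$ whenever the irreducible factors of $f$ have degree at most four.

Both theorems follow from one vanishing statement. Write $H^1_\ur$ for the group of classes that are trivial on every inertia group. The letter $\chi$ always denotes a finite order character $\Gal(K_\infty/K)\to k^\times$, and ``almost all'' means ``all but finitely many''.

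\begin{lthm}\label{thmC}
Let $V$ be a continuous representation over $k$, unramified outside $\Sigma$, which is either
\begin{enumerate}[(a)]
\item a character of $G_K$, or
\item an irreducible two-dimensional representation of $G_\QQ$ with cyclotomic determinant.
\end{enumerate}
Then $H^1_\ur(K,V\otimes\chi)=0$ for almost all $\chi$.
\end{lthm}

These results do not settle the boundedness problem for arbitrary number fields, and they say nothing about the cyclotomic tower. Theorem~\ref{thmA} is confined to $p=2$ because of the determinant condition in (b): modulo $2$ the cyclotomic character is trivial.

We now outline the proof and its sources. In \S\ref{S:classes} we attach to $V$ a Kummer class $\xi$ on a modular curve. Its expansion at the cusp is a big Witt vector. We show that this expansion is nonzero by means of the theorem of F.~Calegari, V.~Dimitrov and Y.~Tang \cite{CDT}. In \S\ref{S:ram} we transfer this to CM points, which are canonical lifts of their reductions, and deduce that the $\chi$-twisted sum of the values of $\xi$ is ramified above $p$. In \S\ref{S:descent} one step of Kolyvagin's descent gives Theorem~\ref{thmC}.

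The earlier results closest to \S\ref{S:ram} are those of M.-L.~Hsieh \cite{Hs} on Rankin--Selberg $L$-values and of A.~Burungale \cite{Bu} on $p$-adic Abel--Jacobi images of Heegner cycles modulo $p$. See also the work of C.~Cornut \cite{Co} and V.~Vatsal \cite{Va}. Working with $\xi$ itself, in place of an $L$-value or a logarithm, avoids periods, Manin constants and integral $p$-adic Hodge theory. This is what permits $p=2$ and arbitrary ramification at $p$.

The combination of a trace argument with Zariski density is due to Sinnott and, for CM points, to H.~Hida \cite{Hi1}. Hida has since reported a gap in his density theorem \cite{Hi2}, which affects the statements with finitely many exceptions, including the one quoted in \cite{KL}; see \cite{BHTY} for a discussion and for the self-dual case. We therefore prove the density statement we need in \S\ref{S:density}, adapting B.~Edixhoven's use of Hecke correspondences \cite{Ed}. The descent is modelled on \cite{Gr,BD}. For $p=q$, Heegner points were applied to fine Selmer groups by A.~Matar \cite{Ma}.

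\section{Finding auxiliary classes on modular curves}\label{S:classes}
Let $\bW$ denote $p$-typical Witt vectors. Let $\cL$ be a finite extension of $\bW(k)[1/p]$ containing $\mu_p$, with ring of integers $\fO$ and uniformizer $\pi$. We take $\cL$ as large as needed, but always independent of $\chi$. Fix embeddings of $\overline\QQ$ into $\CC$ and into $\overline\cL$. The second one determines a prime $\fp\mid p$ of $K$. For each split prime $\ell$, choose a prime $\fl\mid\ell$ of $K$, taking $\fp$ when $\ell=p$.

\subsection{Expansions}
Write $\fO((t))=\fO[[t]][1/t]$. The ring $\fO((t))[1/p]$ is factorial, with unit group $\cL^\times\times t^\ZZ\times(1+t\fO[[t]])$. Put
\[
\cS(t)=(1+t\fO[[t]])\otimes\FF_p ,
\]
and fix a generator of $\mu_p$. If $V_0$ is a finite $\FF_p$-vector space with trivial action, Kummer theory gives a projection
\[
H^1\big(\fO((t))[1/p],V_0\big)\longrightarrow\cS(t)\otimes V_0 .
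\]
We call the image of a class its \emph{expansion}. The map $\cS(t)\to\cS(t^{1/m})$ is injective for all $m$, because a series with constant term $1$ has a unique $p$-th root with constant term $1$ over $\cL$.

The group $1+t\fO[[t]]$ is the additive group of the ring of big Witt vectors of $\fO$. We use the following standard facts; see \cite[\S1]{He}. The Teichm\"uller element $[\alpha]$ is $1-\alpha t$, and multiplication by it is the substitution $t\mapsto\alpha t$. The Verschiebung $\bV_m$ is $t\mapsto t^m$, and the Frobenius $\bF_m$ is the corresponding norm. We have $\bF_m\bV_m=m$, and $\bF_m$ commutes with $\bV_{m'}$ when $(m,m')=1$. The projection $c$ onto $\bW(\fO)$ is a ring homomorphism, and $c\bV_m=0$ unless $m$ is a power of $p$. Finally,
\begin{equation}\label{eq:witt}
(c\bF_m)_{p\nmid m}:\ \cS(t)\xrightarrow{\ \sim\ }\prod_{p\nmid m}R,\qquad\text{where }R=\bW(\fO)/p .
\end{equation}

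\begin{Lemma}\label{lem:R}
The subring of $R$ generated by the elements $[\zeta]$, for $\zeta$ a root of unity of order not divisible by $p^2$, is isomorphic to the group algebra $k[\mu_p]$.
\end{Lemma}

\begin{proof}
The Frobenius lift of $\bW(k)$ gives a ring homomorphism $\bW(k)\to\bW(\bW(k))\to\bW(\fO)$. It sends a root of unity $\zeta$ of order prime to $p$ to $[\zeta]$. Hence $R$ is a $k$-algebra, and there is a map $k[\mu_p]\to R$ onto the subring in question. The socle of $k[\mu_p]$ is spanned by the sum of the group elements. The Witt vector $\sum_{\zeta^p=1}[\zeta]$ has ghost components $(0,p,p,\dots)$. It is not divisible by $p$, since no Witt vector over $\fO$ has ghost components $(0,1,\dots)$. So the map is injective.
\end{proof}

\subsection{The classes}
Let $V$ be as in Theorem~\ref{thmC}. We construct a modular curve $Y_{/\QQ}$, a commutative algebraic group $\cA_{/\QQ}$, a morphism $u:Y\to\cA$, and a $G_\QQ$-map $\vartheta:\cA[p]\to V_0$. Here $V_0$ is a vector space over a finite field $k_0\subset k$, spanned by the image of $\vartheta$, and $V=V_0\otimes\lambda$ for a character $\lambda:G_K\to k_0^\times$. We also define integers $f_1,f_2$ and $N_0$.

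If $e=(e_1,e_2)$ is a $\widehat\ZZ$-basis of the Tate module of an elliptic curve $E$, we write $e_i/m$ for the image of $e_i$ in $E[m]$. In both cases, $(E,e)$ will determine a point of $Y$.

\medskip\noindent\emph{Case (a).}
Take $\cA=\mathbb G_m$ and $V_0=\mu_p\otimes k_0$. This determines $\lambda$, which we view as an idele class character. Let $\lambda_1$ and $\lambda_2$ be its restrictions to
\[
\ZZ_q^\times\times\prod_{\ell\ne q\text{ split}}\cO_{K,\fl}^\times
\qquad\text{and}\qquad
\prod_{\ell\ne q\text{ split}}\cO_{K,\bar\fl}^\times ,
\]
regarded as Dirichlet characters. Let $f_1$ be the conductor of $\lambda_1$. It is not divisible by $p^2$. Let $f_2$ be the least common multiple of $p^2$ and the conductor of $\lambda_2$. Choose a split prime $\nu\nmid6qf_1f_2$, and put $N_0=\nu f_1f_2$. Let $Y$ classify triples $(E,C,P)$, where $C$ is a subgroup of order $\nu$ and $P$ is a point of order $\operatorname{lcm}(f_1,f_2)$. A basis $e$ gives
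\[
C=\langle e_1/\nu\rangle,\qquad P=e_1/f_1+e_2/f_2 .
\]

Over any base on which $\nu$ is invertible, there is a unique unit $\theta_{E,C}$ on $E\smallsetminus C$ which has divisor $\nu(0)-C$ and is fixed by the norms along $[2]$ and $[3]$. This is Robert's function, and it is constructed as in \cite[Proposition~1.3]{Ka}: if $f$ has this divisor and its two norms are $c_2f$ and $c_3f$, then $c_2^8=c_3^3$ and $\theta_{E,C}=c_2^{-3}c_3f$. By uniqueness, these functions are compatible with norms along all isogenies of degree prime to $\nu$. In particular they are even. Put $u(E,C,P)=\theta_{E,C}(P)$.

On the Tate curve with parameter $Q$, and with $C=\mu_\nu$, we have
\begin{equation}\label{eq:theta}
\theta_{E,C}(z)=\frac{\Theta(z,Q)^\nu}{\Theta(z^\nu,Q^\nu)},\qquad
\Theta(z,Q)=\prod_{m\ge0}(1-Q^mz)\prod_{m\ge1}(1-Q^mz^{-1}),
\end{equation}
since the quotient has the defining properties.

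\medskip\noindent\emph{Case (b).}
Take $\lambda=1$ and $f_1=f_2=1$. By Serre's conjecture \cite{KW,Ki}, $V$ is modular. It then arises in weight two on $\Gamma_1(M)$, where $M$ is its conductor times a power of $p$; see \cite[\S2]{Ri}. We may assume $p^2\mid M$. Then $\Gamma_0(M)/\{\pm1\}$ has no element of order $p$, so Carayol's argument \cite{Ca} applies for every $p$ and allows us to take the nebentypus trivial.

Put $N_0=M$, $Y=Y_0(M)$, $\cA=J_0(M)$ and $u(x)=[x]-[\infty]$. A basis $e$ gives the subgroup $\langle e_1/M\rangle$. The module $\cA[p]\otimes k$ has a nonzero quotient on which all the Hecke operators act by scalars and all of whose composition factors are isomorphic to $V$. Taking a simple quotient of it, we obtain $\vartheta:\cA[p]\to V_0$, where $V_0$ is a model of $V$ over a finite field. It satisfies $\vartheta T_\ell=\alpha_\ell\vartheta$ with $\alpha_\ell\in k_0$ for every prime $\ell$. Here $T_\ell$ means $U_\ell$ if $\ell\mid M$.

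\medskip
In both cases, $p\mid N_0$, every prime factor of $N_0$ lies in $\Sigma$, and $u$ extends to the smooth models over $\ZZ[1/N_0]$. For each prime $\ell\nmid N_0$ with $\ell\equiv-1\pmod{f_1f_2}$, there is an endomorphism $T_\ell$ of $\cA$ such that
\begin{equation}\label{eq:hecke}
\sum_{\#C'=\ell}u(x/C')=T_\ell\,u(x),\qquad \Phi^2-T_\ell\Phi+\ell=0\ \text{ on }\cA_{/\FF_\ell},
\end{equation}
where $\Phi$ is the Frobenius endomorphism. In case (b) this is the Eichler--Shimura relation. In case (a) we take $T_\ell=\ell+1$, because norm compatibility evaluates the sum as $\theta_{E,C}(P)^\ell\theta_{E,C}(\ell P)=\theta_{E,C}(P)^{\ell+1}$.

Let $\xi\in H^1(Y,V_0)$ be the image under $\vartheta$ of the Kummer class of $u$. On modular curves of higher level, define
\[
\xi_\lambda(e_1,e_2)=\sum_{(a_1,a_2)\in\Omega}\lambda_1(a_1)\lambda_2(a_2)\,\xi(a_1e_1,a_2e_2),\qquad
\Omega=\big((\ZZ/f_1)^\times\times(\ZZ/f_2)^\times\big)/\{\pm1\}.
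\]
In case (b) this is just $\xi$.

\subsection{Non-vanishing at the cusp}
We use the following form of \cite[Theorem~1.0.1]{CDT}.

\begin{Th}[Calegari--Dimitrov--Tang]\label{thm:CDT}
Let $f$ be a holomorphic function on the upper half plane which is modular of integral weight for a subgroup of finite index in $\mathrm{SL}_2(\ZZ)$ and meromorphic at the cusps. If $f\in\ZZ[[e^{2\pi iz}]]$, then $f$ is modular for a congruence subgroup.
\end{Th}

Assume that $G_\cL$ acts trivially on $V_0$. Let $\bz=(\zeta_m)_m$ be a compatible system of primitive roots of unity. Give the Tate curve with parameter $Q=t^{f_2}$ the basis $e_1=\bz$, $e_2=(Q^{1/m})_m$. Let $c_{\bz}\in R\otimes V_0$ be the image under $c$ of the expansion of $\xi_\lambda$ at this point.

\begin{Prop}\label{prop:cusp}
We have $c_{\bz}\neq0$. A change of $\bz$ multiplies $c_{\bz}$ by an element of $k_0^\times$.
\end{Prop}

\begin{proof}
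\emph{Case (a).} Evaluate \eqref{eq:theta} at $z=\zeta_{f_1}^{a_1}t^{a_2}$, with $0<a_2<f_2$. The denominator is a series in $t^\nu$, so $c$ kills it. The factors of the numerator have the form $1-\alpha t^m$ with $m\equiv\pm a_2\pmod{f_2}$. As $p\mid f_2$, these $m$ are prime to $p$, so only $m=1$ contributes. Therefore
\[
c_{\bz}=\nu\sum_{a\in(\ZZ/f_1)^\times}[\zeta_{f_1}^a]\otimes\lambda_1(a),
\]
which gives the second assertion. By Lemma~\ref{lem:R}, the sum lies in $k[\mu_p]\otimes k_0$. Map it to $k[\mu_p]$ by multiplication. We obtain the Gauss sum of a primitive character of conductor prime to $p$, which is a nonzero scalar, times a nonzero linear combination of distinct elements of $\mu_p$. Hence $c_{\bz}\ne0$.

\emph{Case (b).} The expansion $\xi(t)$ does not depend on $\bz$. The Hecke relations, evaluated on the Tate curve, read
\[
(\bF_\ell+\bV_\ell)\xi(t)=\alpha_\ell\,\xi(t)\quad(\ell\nmid M),\qquad
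\bF_\ell\,\xi(t)=\alpha_\ell\,\xi(t)\quad(\ell\mid M,\ \ell\ne p).
\]
By induction, $c\bF_m\xi(t)$ is a multiple of $c\xi(t)$ for every $m$ prime to $p$. In view of \eqref{eq:witt}, it suffices to show that $\xi(t)\neq0$. Suppose that $\xi(t)=0$.

Put $V_1=\vartheta(\cA[p])$. The class $\xi$ comes from a geometrically connected \'etale $V_1$-torsor $X'\to X_0(M)$ over $\QQ$, which has a rational point above $\infty$. This torsor splits over $\QQ((t))$. So over $\fO((t))[1/p]$ its Kummer class has trivial components in $\cL^\times$ and in $t^\ZZ$. As $\xi(t)=0$, the torsor splits over $\fO((t))[1/p]$.

For a prime $\ell\ne p$, let $\fO_\ell$ be the ring of integers of a finite extension of $\QQ_\ell$ over which $V_1$ and $\mu_p$ are constant. The group $1+t\fO_\ell[[t]]$ is $p$-divisible, so the same argument shows that the torsor splits over $\fO_\ell((t))[1/\ell]$. Put $\fO_p=\fO$.

Choose $h\in\QQ(X')$ which is integral over $\ZZ[j]$ and generates $\QQ(X')$ over $\QQ(j)$. Its expansion at the rational point lies in $\QQ((t))$ and in $\fO_\ell((t))[1/\ell]$ for every $\ell$. It is integral over the normal ring $\fO_\ell((t))$, so it belongs to that ring. Hence $h\in\ZZ((t))$. Apply Theorem~\ref{thm:CDT} to the product of $h$ and a power of the discriminant cusp form. We find that some $X(N')\to X_0(M)$ factors through $X'$ over $\CC$.

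The factorization which sends $\infty$ to the rational point is unique, so it is defined over $\QQ(\mu_{N'})$. The covering automorphisms of $X(N')\to X_0(M)$ are also defined over $\QQ(\mu_{N'})$, and their group surjects onto $V_1$. So $G_{\QQ(\mu_{N'})}$ acts trivially on $V_1$. Then $G_\QQ$ acts on $V$ through an abelian quotient, which contradicts irreducibility.
\end{proof}

\section{A density result for CM points modulo \texorpdfstring{$p$}{p}}\label{S:density}
Write $\cO_K=\ZZ+\ZZ w$, $\cO_n=\ZZ+q^n\cO_K$, $\cO_{K,q}=\cO_K\otimes\ZZ_q$ and $\widehat K=K\otimes\widehat\ZZ$. For $\ell\mid D$, let $\varpi_\ell$ be a uniformizer of $K\otimes\QQ_\ell$. Define a basis $e^{(n)}$ of $\widehat\cO_n$ by
\[
e^{(n)}_\ell=\begin{cases}
\text{the idempotents of $K_\fl$ and $K_{\bar\fl}$}&\text{if $\ell\ne q$ is split},\\
(w,1)&\text{if $\ell\neq q$ is inert},\\
(\varpi_\ell,1)&\text{if }\ell\mid D,\\
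(q^nw,1)&\text{if }\ell=q.
\end{cases}
\]
For $s\in\widehat K^\times$, the pair $se^{(n)}$ is a basis of the Tate module of $\CC/(K\cap s\widehat\cO_n)$. Let $x_n(s)$ be the resulting point of $Y$, or of a modular curve of higher level. By the main theorem of complex multiplication, the Artin symbol of $s'$, suitably normalized, sends $x_n(s)$ to $x_n(s's)$. We use this normalization throughout.

Let $B$ be the kernel of the map
\[
\ZZ_q^\times\times\prod_{\ell\neq q}(\cO_K\otimes\ZZ_\ell)^\times\longrightarrow(\ZZ/f_1)^\times\times(\ZZ/f_2)^\times
\]
given by the action on $e_1/f_1$ and $e_2/f_2$. Put $G=\widehat K^\times/K^\times B$, and let $G^0$ be the group obtained in the same way from $f_1=f_2=1$. The character $\lambda$ factors through $G$, and the kernel of $G\to G^0$ is $\Omega$. We fix a decomposition
\[
G=\Delta\times\Gamma,\qquad\Delta\text{ finite},\qquad\Gamma\simeq G/\Delta=\Gal(K_\infty/K).
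\]
Let $U_n$ be the image of $1+q^n\cO_{K,q}$ in $G$ or in $G^0$. For large $n$ we have $U_n\subset\Gamma$ and $[U_n:U_{n+1}]=q$. The points $x_n(s)\in Y$ are then defined over the class field $H_n$ with $\Gal(H_n/K)=G/U_n$.

An element of $K^\times$ whose component at $q$ lies in $\QQ_q^\times$ is rational. So an ideal $\fb$ prime to $q$ is trivial in $G^0$ exactly when it is generated by a rational number, and
\begin{equation}\label{eq:torsion}
\text{$\fb$ has finite order in $G^0$}\iff\fb=\bar\fb .
\end{equation}
In particular, all primes above $\Sigma$ are finitely decomposed in $K_\infty$; those above $q$ are ramified.

Let $\Delta_0\subset\Delta$ be generated by $\Omega$ and the $\varpi_\ell$. Each of its elements is uniquely the product of an element of $\Omega$ and an idele $\varpi_d=\prod_{\ell\mid d}\varpi_\ell$, where $d$ is a positive squarefree divisor of $D$. Fix a set $\cT\subset\widehat K^\times$ of representatives for $\Delta/\Delta_0$, with $1\in\cT$. Write $j_n(s)\in k$ for the reduction of the $j$-invariant of $x_n(s)$.

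\begin{Prop}\label{prop:dense}
Let $\mathcal N$ be an infinite set of positive integers, let $\gamma_0\in\cO_{K,q}^\times$, and let $m\ge1$. Then
\[
\Xi=\big\{(j_n(\gamma\delta))_{\delta\in\cT}\ :\ n\in\mathcal N,\ \gamma\in\gamma_0(1+q^m\cO_{K,q})\big\}
\]
is Zariski dense in $\mathbb A^{\cT}_k$.
\end{Prop}

\begin{proof}
Since $p$ splits in $K$ and $p\neq q$, the curve attached to $x_n(s)$ is the canonical lift of an ordinary curve with endomorphism ring $\cO_n$. So $j_n(s)$ determines $n$. Hence $\Xi$ is infinite and each coordinate is finite-to-one on it. Let $Z$ be its closure and $Z_1$ a component of positive dimension. Over $k(Z_1)$, choose elliptic curves $E_\delta$ whose $j$-invariants are the coordinates. These invariants are non-constant.

\emph{Step 1: the $E_\delta$ are pairwise geometrically non-isogenous.}
An isogeny $E_\delta\to E_{\delta'}$, say of degree $d$, specializes at infinitely many points of $\Xi$, and it lifts to the canonical lifts. So for infinitely many $n$ there is $\alpha\in K^\times$ such that $\beta=\alpha\delta/\delta'$ lies in $\widehat\cO_n$ and generates an ideal of index $d$. Put $v=\ord_qd$. For $n>v$ we have $\beta_q\in\QQ_q^\times(1+q^{n-v}\cO_{K,q})$. Away from $q$, the idele $\beta$ generates an integral ideal $\fb$ of norm at most $d$. Thus $\delta/\delta'\in\fb\,U_{n-v}$ in $G^0$. Some $\fb$ occurs for infinitely many $n$, and then $\delta/\delta'=\fb$ in $G^0$. By \eqref{eq:torsion} we get $\fb=\bar\fb$. So $\delta/\delta'\in\Delta_0$, that is, $\delta=\delta'$.

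\emph{Step 2: for $\ell\neq p$, the Galois group of $k(Z_1)$ has open image in $\prod_\delta\mathrm{SL}(T_\ell E_\delta)$.}
The image in each factor is open by Igusa's theorem. If the Lie algebra of the image were smaller than $\prod\mathfrak{sl}_2$, its projection to some pair of factors would be the graph of an isomorphism. After a finite extension, the geometrically equivariant maps $V_\ell E_\delta\to V_\ell E_{\delta'}$ would form a line. Descend to a field finitely generated over $\FF_p$. Its Galois group acts on this line by a character. Both determinants are cyclotomic, so the character has order at most two. Tate's isogeny theorem over finitely generated fields, due to Zarhin and Mori \cite[Chapter~XII]{MB}, now contradicts Step~1.

\emph{Step 3.}
Choose a split prime $\ell\nmid pq$ such that $\fl$ has a generator congruent to $1$ modulo $q^m$. The class of $\fl$ in $G^0$ lies in $U_m$. So for every $i$, each point of $\Xi$ is joined to a point of $\Xi$ by cyclic isogenies of degree $\ell^i$ in all coordinates. Having such a neighbour in $Z$ is a closed condition. Hence there are cyclic subgroups $C_\delta\subset E_\delta$ of order $\ell^i$ with $(j(E_\delta/C_\delta))_\delta\in Z$.

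All Galois conjugates of this point lie in $Z$. By Step~2, the orbit of $(C_\delta)_\delta$ contains a product of sets of size $\ell^{i-i_0}$, with $i_0$ independent of $i$. Since $\operatorname{End}(E_\delta)=\ZZ$, distinct cyclic subgroups of the same order give distinct $j$-invariants. A polynomial vanishing on $Z$ therefore vanishes on product sets all of whose sides are arbitrarily large, so it is zero.
\end{proof}

\section{Ramification of the twisted classes above \texorpdfstring{$p$}{p}}\label{S:ram}

\subsection{From canonical lifts to the cusp}
For a perfect $k$-algebra $\Lambda$, put $\fO_\Lambda=\bW(\Lambda)\otimes_{\bW(k)}\fO$. Let $\FF$ be an algebraic closure of $k((t))$. Embed $\fO((t))$ in $\fO_\FF$ by sending $t$ to its Teichm\"uller lift.

\begin{Lemma}\label{lem:power}
If a unit $g$ of $\fO((t))[1/p]$ is a $p$-th power in $\fO_\FF[1/p]$, then its image in $\cS(t)$ is trivial.
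\end{Lemma}

\begin{proof}
Let $\cE$ be the fraction field of the $\pi$-adic completion of $\fO((t))$, and let $\cE'$ be its maximal unramified extension. The field $\fO_\FF[1/p]$ is the completion of the henselian field $\bigcup_m\cE'(t^{1/p^m})$. So $g^{1/p}\in\cE'(t^{1/p^m})$ for some $m$.

Suppose that $g^{1/p}\notin\cE'$. The norm of $t^{1/p^m}$ down to $\cE'(g^{1/p})$ is $t^{1/p}$ times a root of unity. That root of unity lies in $\cL$, because $\cL$ is algebraically closed in $\fO_\FF[1/p]$. Hence $\cE'(g^{1/p})=\cE'(t^{1/p})$. In all cases, Kummer theory lets us multiply $g$ by a power of $t$ so that $\cE(g^{1/p})/\cE$ is unramified.

Write $g=\pi^it^{i'}g_1$ with $g_1\in\fO[[t]]^\times$. Valuations show that $p\mid i$. The reduction of $t^{i'}g_1$ is then a $p$-th power in a separable extension of $k((t))$, so $p\mid i'$. Thus we may assume $g=g_1$. The normalization of $\fO[[t]]$ in the extension generated by $g^{1/p}$ is \'etale at every prime of height one. It is therefore \'etale, by purity of the branch locus. Since $\fO[[t]]$ is strictly henselian, $g$ is a $p$-th power in $\fO[[t]]$.
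\end{proof}

Let $N$ be a multiple of $p$ whose prime-to-$p$ part $N'$ is at least $3$, and assume $\mu_N\subset\cL$. For a primitive $N$-th root of unity $\zeta$, let $Y(N)_\zeta$ be the component of $Y(N)_{/\cL}$ containing the Tate curve with parameter $t^N$ and level structure $(\zeta,t)$. Expansions on $Y(N)_\zeta$ are taken at this point.

\begin{Defi}
A point $(E,P_1,P_2)\in Y(N)(\cL)$ is \emph{canonical} if $E$ is the canonical lift of an ordinary curve over $k$, and the $p$-parts of $P_1$ and $P_2$ lie in the multiplicative and the \'etale factor of $E[p^\infty]$ respectively.
\end{Defi}

The points $x_n(s)$ are canonical, the two factors being $E[\fp^\infty]$ and $E[\bar\fp^\infty]$.

\begin{Prop}\label{prop:indep}
Let $\eta_i\in H^1(Y(N)_{\zeta_i},V_0)$ for $1\le i\le m$. Suppose that
\[
\eta_1(x_1)+\dots+\eta_m(x_m)=0\quad\text{in }H^1(\cL,V_0)
\]
for a set of tuples of canonical points whose reduced $j$-invariants are Zariski dense in $\mathbb A^m_k$. Then the expansion of $\eta_1$ is zero.
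\end{Prop}

\begin{proof}
By applying linear forms, we may assume $V_0=\mu_p$. There is a polynomial $\Psi\in\fO[X]$, nonzero modulo $\pi$, such that $\eta_i$ is the Kummer class of a unit $g_i$ on the open set $\Psi(j)\neq0$.

Let $I_{/k}$ classify ordinary elliptic curves with $\Psi(j)$ invertible, together with an embedding of $\mu_N$ and a point of order $N'$ that pairs with $\mu_{N'}$ in the standard way. This is an open subset of an Igusa curve, so it is smooth, affine and irreducible \cite[Chapter~12]{KM}. For a perfect $k$-algebra $\Lambda$, the canonical lift and the splitting of its $p$-divisible group give a map
\[
I(\Lambda)\longrightarrow Y(N)_{\zeta_i}(\fO_\Lambda[1/p]),\qquad y\longmapsto y^{\rm can},
\]
functorial in $\Lambda$. For $\Lambda=k$, its image consists of all canonical points at which $\Psi(j)$ is a unit.

Now let $\Lambda$ be the perfection of the coordinate ring of $I^m$, with universal point $(y_i)$. Since $\Lambda$ is a domain,
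\[
\prod_ig_i(y_i^{\rm can})=\pi^vg\qquad\text{with }v\in\ZZ,\ g\in\fO_\Lambda^\times .
\]
By hypothesis, this element becomes a $p$-th power at a dense set of points of $I^m(k)$. In particular $p\mid v$.

There is an integer $b$ such that, for every algebraically closed field $k'\supset k$, a unit of $\fO_{k'}$ is a $p$-th power if and only if it is one modulo $p^b$. Witt coordinates make $(\fO_{k'}/p^b)^\times$ the group of $k'$-points of a commutative algebraic group over $k$, and the $p$-th powers form a closed subgroup. The morphism defined by $g$ sends a dense set into this subgroup, and hence all of $I^m$. So $\prod_ig_i(y_i^{\rm can})$ is a $p$-th power in $\fO_\FF[1/p]$ for every $(y_i)\in I^m(\FF)$.

Take $y_2,\dots,y_m\in I(k)$, and let $y_1$ be the Tate curve over $\FF$ with parameter $t^N$ and its standard level structure. The Teichm\"uller lifts of the elements $t^{1/p^i}$ split the $p$-divisible group of the Tate curve over $\fO_\FF$. So $y_1^{\rm can}$ is the Tate point of $Y(N)_{\zeta_1}$. Thus the value of $g_1$ there is a constant times a $p$-th power in $\fO_\FF[1/p]$, and Lemma~\ref{lem:power} applies.
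\end{proof}

\subsection{The twisted classes}
If $\chi$ has large order, there is a unique $n$ with $\ker(\chi|_\Gamma)=U_n$. Define
\[
\kappa_\chi=\cores_{H_n/K}\big(\xi(x_n(1))\otimes1\big)\in H^1(K,V_0\otimes\lambda\chi)=H^1(K,V\otimes\chi).
\]

\begin{Th}\label{thm:ram}
For almost all $\chi$, the class $\kappa_\chi$ is ramified at $\fp$.
\end{Th}

\begin{proof}
Enlarge $k_0$ so that it contains $\mu_{q^2}$, and let $q^r$ be the number of its roots of unity of $q$-power order. Suppose that $\kappa_\chi$ is unramified at $\fp$ for infinitely many $\chi$. The conductor of $H_n$ at $\fp$ is bounded, so we may assume that $\cL$ contains every $H_n$. For these $\chi$,
\[
\sum_{\sigma\in G/U_n}\lambda\chi(\sigma)\,\xi(x_n(\sigma))=0\quad\text{in }H^1(\cL,V_0)\otimes_{k_0}k_0(\chi).
\]

Let $\gamma\in\cO_{K,q}^\times$. Multiply this equation by $\chi(\gamma)^{-1}$ and take the trace from $k_0(\chi)$ to $k_0$. The degree of that extension is a power of $q$, and the trace kills every $q$-power root of unity outside $k_0$. So only the terms with $\sigma\in\gamma\Delta U_{n-r}$ survive. For large $n$, the character $\lambda$ is trivial on $U_{n-r}$, and $b\mapsto\beta_b=1+f_2bq^{n-r}w$ is an isomorphism $\ZZ/q^r\simeq U_{n-r}/U_n$. Put $\varepsilon(b)=\chi(\beta_b)$. This is a faithful character of $\ZZ/q^r$. After passing to an infinite subset of the $\chi$, we may assume that it is independent of $\chi$. We obtain
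\begin{equation}\label{eq:short}
\sum_{\delta\in\Delta}\ \sum_{b\bmod q^r}\lambda(\delta)\varepsilon(b)\,\xi(x_n(\gamma\delta\beta_b))=0 .
\end{equation}

The sums over $\Delta_0$ and over $b$ can be absorbed into a class of fixed level. At $q$, the element $\beta_b$ sends $(e_1,e_2)=(q^nw,1)$ to a basis congruent to $(e_1,e_2+f_2bq^{-r}e_1)$ modulo $q^{n-r}$. At $\ell\mid D$, the element $\varpi_\ell$ sends the lattice $\langle e_1,e_2\rangle$ to $\langle e_1,\ell e_2\rangle$. As $\widehat K^\times$ is commutative, the same formulae hold for every basis $se^{(n)}$. Define
\[
\eta(e_1,e_2)=\sum_d\ \sum_{b\bmod q^r}\lambda(\varpi_d)\lambda_2(d)\varepsilon(b)\ \xi_\lambda\big(e_1,\ d(e_2+f_2bq^{-r}e_1)\big).
\]
Here $d$ runs over the positive squarefree divisors of $D$, and each term is evaluated on the isogenous curve whose Tate module has the indicated basis. This is a class on $Y(N)$ for some $N$ divisible by $pq^rf_2$ and independent of $\chi$. Equation \eqref{eq:short} becomes
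\begin{equation}\label{eq:eta}
\sum_{\delta\in\cT}\lambda(\delta)\,\eta(x_n(\gamma\delta))=0\qquad\text{for all }\gamma\in\cO_{K,q}^\times .
\end{equation}

On the Tate curve of Proposition~\ref{prop:cusp}, the change of basis indexed by $(d,b)$ replaces $t$ by $(\zeta_{q^r}^bt)^d$. Since $p\nmid D$, the map $c$ kills the terms with $d>1$. So $c$ sends the expansion of $\eta$ to
\[
P(\zeta_{q^r})\,c_{\bz},\qquad\text{where }P(\zeta)=\sum_{b\bmod q^r}[\zeta^b]\otimes\varepsilon(b)\in R\otimes k_0 .
\]
By Lemma~\ref{lem:R} and the faithfulness of $\varepsilon$, the sum of $P(\zeta)$ over all primitive $q^r$-th roots of unity $\zeta$ is $q^r$, which is a unit. By Proposition~\ref{prop:cusp}, there is therefore a $\zeta$ such that $\eta$ has nonzero expansion on every component $Y(N)_{\zeta_N}$ with $\zeta_N^{N/q^r}=\zeta$.

Pass to a further infinite subset of the $\chi$, so that for each $\delta\in\cT$ the component containing $x_n(\delta)$ is independent of $n$. An element $\gamma\in\cO_{K,q}^\times$ permutes the components through its norm. The norm maps onto $\ZZ_q^\times$ because $q\nmid D$. So we can choose $\gamma_0$ such that $\eta$ has nonzero expansion on the component containing $x_n(\gamma_0)$. For $\gamma\in\gamma_0(1+N\cO_{K,q})$, each point $x_n(\gamma\delta)$ stays on a fixed component. By \eqref{eq:eta} and Propositions~\ref{prop:dense} and~\ref{prop:indep}, that expansion is zero. This is a contradiction.
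\end{proof}

\section{Vanishing of unramified classes}\label{S:descent}
We first record a local observation. Let $v$ be a prime of $K$ above $\Sigma$, and let $W$ be a finite-dimensional $k[G_K]$-module. The decomposition group of $v$ is open in $\Gal(K_\infty/K)$. So $H^0(K_v,W\otimes\chi)=0$ for almost all $\chi$. The local unramified cohomology group has the same dimension as $H^0$. Hence
\begin{equation}\label{eq:local}
H^0(K_v,W\otimes\chi)=H^1_\ur(K_v,W\otimes\chi)=0\qquad\text{for almost all }\chi .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Put $W=V\otimes\chi$ and $W^\vee=\Hom(W,\mu_p\otimes k)$. The representations $V$ in the theorem are permuted by this duality. So it suffices to prove that $H^1_\ur(K,W^\vee)=0$ when $\chi$ has large order. Suppose that $s$ is a nonzero element of this group. Write $\kappa=\kappa_\chi$, and let $S$ be the set of primes dividing $qN_0$. By \eqref{eq:local}, $s$ is locally trivial above $S$.

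Let $H$ be the Galois closure over $\QQ$ of $H_n(\mu_{N_0},\cA[p])$. It is the compositum of the field cut out by $\chi$ and a Galois extension $H^*/\QQ$ independent of $\chi$. The group $\Gal(H/H^*)$ is a $q$-group that acts on $W$ through $\chi$, and $\chi^2$ is nontrivial on it. Hence $H^1(\Gal(H/K),-)$ vanishes on $W$ and on $W^\vee$. So restriction to $G_H$ is injective, and we regard $\kappa$ and $s$ as homomorphisms on $G_H$. Let $\tau$ be complex conjugation. We let it act on the vector space $W=V_0\otimes\lambda\chi$ through $V_0$.

\emph{Step 1: a class ramified at an auxiliary prime.}
Let $\ell\notin S$ be a prime, unramified in $H$, with a Frobenius element $\Phi\in\tau G_H$. Then $\ell$ is inert in $K$, the ideal $\ell\cO_K$ splits completely in $H$, and $\ell\equiv-1\pmod{N_0}$. By \eqref{eq:hecke}, $T_\ell$ kills $\cA[p]$. So $T_\ell=pT'$ for an endomorphism $T'$ of $\cA$.

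Put $x=x_n(1)$, and let $x'=x/C'$ for a subgroup $C'$ of order $\ell$. By complex multiplication, $x'$ is defined over a cyclic extension of $H_n$ of degree $\ell+1$, and its conjugates are the $\ell+1$ such quotients of $x$. This extension is abelian over $K$, totally ramified above $\ell$, and unramified elsewhere. Let $\sigma$ generate its Galois group. Put
\[
y=u(x),\qquad y'=u(x'),\qquad z=\tfrac{\ell+1}p\,y'-T'y,\qquad\mathcal D=\sum_{i=1}^\ell i\sigma^i .
\]
By \eqref{eq:hecke}, $z$ has trace zero and $(\sigma-1)\mathcal Dy'=pz$. Let $g\mapsto z_g$ be the cocycle on $\langle\sigma\rangle$ with $z_\sigma=z$, inflated to $G_{H_n}$. Choose $y''\in\cA(\overline\QQ)$ with $py''=\mathcal Dy'$. Then
\[
d(g)=(g-1)y''-z_g
\]
is a cocycle on $G_{H_n}$ with values in $\cA[p]$.

If $g$ lies in an inertia group outside $S$, then $d(g)$ and $-z_g$ have the same reduction. Reduction is injective on $\cA[p]$, so $d$ is unramified outside $S\cup\{\ell\}$. At $\ell$ the CM curve is supersingular, so the reductions satisfy $\bar y'=\Phi\bar y$. Also $\Phi^2\bar y=\bar y$. The value of the Kummer class of $y$ at $\Phi^2$ reduces to
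\[
(\Phi^2-1)\tfrac1p\bar y=\big(T'\Phi-\tfrac{\ell+1}p\big)\bar y=-\Phi^{-1}\bar z .
\]
The same calculation holds for the conjugates of $x$ and $x'$ over $K$. Therefore the class $d_\chi=\cores_{H_n/K}(\vartheta d\otimes1)\in H^1(K,W)$ is unramified outside $S\cup\{\ell\}$, and
\[
d_\chi(\tilde\sigma)=\tau\kappa(\Phi^2)
\]
for a lift $\tilde\sigma$ of $\sigma$ to the inertia group at $\ell$.

\emph{Step 2: reciprocity.}
The local invariants of $d_\chi\cup s$ sum to zero. They vanish above $S$, where $s$ is locally trivial. They also vanish outside $S\cup\{\ell\}$, where both classes are unramified. At $\ell$ the local Galois group acts trivially on $W$ and on $\mu_p$, so the invariant is a nonzero multiple of $\langle d_\chi(\tilde\sigma),s(\Phi^2)\rangle$. Hence $\langle\tau\kappa(\Phi^2),s(\Phi^2)\rangle=0$.

For $g\in G_H$ we have $(\tau g)^2=(\tau g\tau)g$. By the Chebotarev density theorem,
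\begin{equation}\label{eq:pair}
\langle a(g),b(g)\rangle=0\qquad\text{for all }g\in G_H,
\end{equation}
where $a$ and $b$ are the homomorphisms
\[
a(g)=\tau\kappa(\tau g\tau)+\tau\kappa(g),\qquad b(g)=s(\tau g\tau)+s(g).
\]

\emph{Step 3: the contradiction.}
In case (a), $\kappa\neq0$ by Theorem~\ref{thm:ram}. The two summands of $a$ transform under $\Gal(H/H^*)$ by the distinct characters $\chi^{-1}$ and $\chi$, so $a\ne0$. In the same way $b\neq0$. As $W$ is a line, \eqref{eq:pair} makes $G_H$ the union of the two proper subgroups $\ker a$ and $\ker b$. This is impossible.

In case (b), $V$ remains irreducible on $G_K$, because it is unramified at the primes dividing $D$. So $W=V\otimes\chi$ and $W^\vee\simeq V\otimes\chi^{-1}$ are irreducible and not isomorphic. Conjugation by $\tau$ gives classes $\kappa^\tau\in H^1(K,W^\vee)$ and $s^\tau\in H^1_\ur(K,W)$, and
\[
a=\kappa^\tau+\tau\kappa,\qquad b=\tau s^\tau+s .
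\]
By Theorem~\ref{thm:ram}, $\kappa$ is ramified at $\fp$, whereas $s^\tau$ is nonzero and unramified. So $\kappa$ and $s^\tau$ are linearly independent, and the same holds for $\kappa^\tau$ and $s$. By Schur's lemma,
\[
(\kappa,s^\tau,\kappa^\tau,s):G_H^{\rm ab}\otimes k\longrightarrow W^2\oplus(W^\vee)^2
\]
is surjective. Hence $(a,b)$ maps $G_H^{\rm ab}\otimes k$ onto $W\oplus W^\vee$. Polarizing \eqref{eq:pair} gives
\[
\langle a(g),b(g')\rangle+\langle a(g'),b(g)\rangle=0,
\]
and this identity extends $k$-bilinearly. Choose $g$ and $g'$ with $b(g)=0$ and $\langle a(g),b(g')\rangle\ne0$. This is a contradiction.
\end{proof}

\section{Consequences for class groups and fine Selmer groups}\label{S:cons}

\begin{Defi}
A finite-dimensional $k[G_K]$-module is \emph{admissible} if it is unramified outside $\Sigma$ and each of its composition factors is, as a $G_K$-module, one of the representations in Theorem~\ref{thmC}.
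\end{Defi}

\begin{Lemma}\label{lem:bounded}
If $W$ is admissible, then $\dim_kH^1_\ur(K_n,W)$ is bounded as $n\to\infty$.
\end{Lemma}

\begin{proof}
Let $S\subset\Sigma$ be a finite set containing $p$, $q$ and the primes at which $W$ ramifies. By \eqref{eq:local}, for almost all $\chi$ and every subquotient $W'$ of $W$,
\[
H^1_\ur(K,W'\otimes\chi)=\ker\Big(H^1(G_S(K),W'\otimes\chi)\to\bigoplus_{v\mid S}H^1(K_v,W'\otimes\chi)\Big).
\]
Here $G_S$ denotes the Galois group of the maximal extension unramified outside $S$. The local groups $H^0$ vanish, so this kernel is left exact in $W'$. Theorem~\ref{thmC} now gives $H^1_\ur(K,W\otimes\chi)=0$ for almost all $\chi$. By Shapiro's lemma, $H^1_\ur(K_n,W)$ is the direct sum of these groups over the characters of $\Gal(K_n/K)$.
\end{proof}

\subsection{Class groups}

\begin{Th}\label{thm:class}
Let $L/K$ be a finite extension such that the permutation module $\Ind_{G_L}^{G_K}k$ is admissible. Then $\ord_p(h(LK_n))$ is constant for $n\gg0$.
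\end{Th}

\begin{proof}
By Shapiro's lemma and class field theory, $\Hom(\Cl(LK_n),k)$ is a direct summand of $H^1_\ur(K_n,\Ind_{G_L}^{G_K}k)$. So the $p$-rank of $\Cl(LK_n)$ is bounded, by Lemma~\ref{lem:bounded}. The degree $[LK_{n+1}:LK_n]$ is prime to $p$, so $\Cl(LK_n)[p^\infty]$ is a direct summand of $\Cl(LK_{n+1})[p^\infty]$. A nonzero complement increases the $p$-rank, and so can occur only finitely often.
\end{proof}

For every $p$, this applies to all abelian extensions $L/K$ unramified outside $\Sigma$. In particular it contains the class number theorem of \cite{KL}, with a proof independent of \cite{Hi1}.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Here $p=2$, so the cyclotomic character is trivial. We claim that each composition factor of $\Ind_{G_F}^{G_\QQ}k$ is a character, or has dimension two and trivial determinant.

In case (i), the Galois closure has group contained in $S_4$. Its largest normal $2$-subgroup acts trivially on every simple module, and the quotient by that subgroup is $1$, $C_3$ or $S_3\simeq\mathrm{SL}_2(\FF_2)$. The claim follows.

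In case (ii), the Galois group of the ring class field is generalized dihedral. A simple module of dimension greater than one is induced from a character $\varphi$ whose conjugate is $\varphi^{-1}$. In characteristic two it has trivial determinant.

In case (iii), the permutation module has Brauer character $(6,0,1,1)$ on the classes of elements of order $1,3,5,5$. The natural module of $\mathrm{SL}_2(\FF_4)\simeq A_5$ and its Frobenius twist have Brauer characters with sum $(4,-2,-1,-1)$. So the composition factors are these two modules and two trivial ones.

The fields $F$ and $K$ have coprime discriminants, so they are linearly disjoint. Hence the permutation module of $FK/K$ is admissible. If $L'/L$ is quadratic, then $\Ind_{G_{L'}}^{G_K}k$ is an extension of $\Ind_{G_L}^{G_K}k$ by itself. So admissibility is preserved by quadratic extensions unramified outside $\Sigma$. The result follows from Theorem~\ref{thm:class}.
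\end{proof}

\subsection{Fine Selmer groups}
Let $A$ be as in Theorem~\ref{thmB}. Let $S\subset\Sigma$ consist of $p$, $q$ and the primes of bad reduction. The $p$-primary fine Selmer group is
\[
\Sel_0(A/K_n)=\ker\Big(H^1(G_S(K_n),A[p^\infty])\to\bigoplus_{v\mid S}H^1(K_{n,v},A[p^\infty])\Big).
\]
The passage from bounded rank to stabilization below follows \cite[\S5]{KL}.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $X_n$ be the inverse image of $\Sel_0(A/K_n)$ in $H^1(G_S(K_n),A[p])$. It surjects onto $\Sel_0(A/K_n)[p]$. At a prime $v\mid S$, its localization lies in $A(K_{n,v})[p^\infty]/p$, which has dimension at most $2\dim A$. The number of such $v$ is bounded, since $S\subset\Sigma$. The classes in $X_n$ that are locally trivial above $S$ lie in $H^1_\ur(K_n,A[p])$. The module $A[p]\otimes k$ is admissible, so Lemma~\ref{lem:bounded} shows that the $p$-rank of $\Sel_0(A/K_n)$ is bounded.

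Since $p\ne q$, restriction and corestriction make $\Sel_0(A/K_n)$ a direct summand of $\Sel_0(A/K_{n+1})$. A nonzero complement increases the $p$-rank. Hence restriction is an isomorphism for all large $n$.
\end{proof}

Finally, the $2$-torsion of the Jacobian of $y^2=f(x)$ is a subquotient of the permutation module on the roots of $f$. So case (i) above justifies the hyperelliptic examples given after Theorem~\ref{thmB}.

\end{document}
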